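\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\b}{\bm b}
\newcommand{\cc}{\bm c}
\newcommand{\X}{\bm X}
\newcommand{\Y}{\bm Y}
\newcommand{\HH}{\bm H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\Leb}{\mathscr L^d}
\newcommand{\dist}{\mathsf d}
\newcommand{\Dt}{\mathcal D}
\newcommand{\uL}{u^{\mathsf L}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{selthm}{Quantitative Selection Theorem}
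\newtheorem*{stabthm}{Stability Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Vanishing viscosity rates for $BV$ vector fields]{On the advection-diffusion equation with $BV$ coefficients: stability of flows and vanishing viscosity rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the vanishing viscosity scheme for the transport equation on the torus with a divergence-free vector field $\b\in L^1_tBV_x$. We prove convergence to the Lagrangian solution with an explicit rate, which depends on $\b$ only through its total variation $M$. For bounded data of bounded variation, the $L^1$ error and the dissipated energy are at most of order $(1+M)|\log\e|^{-1/4}\sqrt{\log|\log\e|}$. Such a bound is new also for $W^{1,1}$ fields. It comes from a stability estimate for regular Lagrangian flows of $BV$ fields. The same estimate bounds the mixing scale from below by $\exp(-CM^4\log^2M)$ for large $M$, where the best earlier bound was the reciprocal of a tower of exponentials.
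\end{abstract}

\maketitle

\section{Introduction}

This paper measures how fast the solutions of the advection-diffusion equation
\begin{equation}\label{eq:VV}\tag{VV}
\begin{cases}
\partial_tv_\e+\dive(v_\e\b)=\e\Delta v_\e&\text{in }(0,T)\times\T^d,\\
v_\e|_{t=0}=v_0^\e
\end{cases}
\end{equation}
approach, as $\e\downarrow0$, the Lagrangian solution of the transport equation
\begin{equation}\label{eq:TE}\tag{TE}
\begin{cases}
\partial_tu+\dive(u\b)=0&\text{in }(0,T)\times\T^d,\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $\T^d=\R^d/\Z^d$, $d\ge2$, and $\b\in L^1((0,T);BV(\T^d;\R^d))$ is divergence-free. We look for estimates in which $\b$ enters only through
\[
M:=\int_0^T|D\b(t,\cdot)|(\T^d)\de t .
\]

\subsection*{The transport equation drifted by $BV$ vector fields}
By the theorems of DiPerna and Lions \cite{DPL} for Sobolev fields and of Ambrosio \cite{A04} for $BV$ fields, $\b$ has a unique regular Lagrangian flow $\X$. Each $u_0\in L^1(\T^d)$ thus has a \emph{Lagrangian solution} $\uL(t,x)=u_0(\X_{t,0}(x))$. The Selection Theorem of Bonicatto, Ciampa and Crippa \cite{BCC} says that $v_\e\to\uL$ in $C_tL^1_x$ whenever $\b\in L^1_tW^{1,1}_x$ and the bounded data $v_0^\e$ converge to $u_0$ in $L^1$. A qualitative selection result for square integrable fields which are $BV$ away from the initial time is proved in \cite{MPS}.

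\subsubsection*{The lack of a rate at the endpoint}
For $\b\in L^1_tW^{1,p}_x$ with $p>1$, it is shown in \cite{BCC} that the stochastic flow converges to $\X$ at the rate $\|\nabla\b\|_{L^1L^p}/|\log\e|$. Further logarithmic rates, some of them sharper, are in \cite{Seis,BN,MS,HS1}. All of them require $p>1$. For $p=1$ the estimate of \cite{BCC} needs extra integrability of $\b$ and depends on the equi-integrability modulus of $\nabla\b$. It is therefore not uniform on bounded subsets of $L^1_tW^{1,1}_x$, and it does not extend to $BV$. The estimates of Nguyen \cite{Ng} do cover $BV$ fields, but they also depend on more than the norm of the field.

The same obstacle appears in Bressan's problem \cite{Br} of bounding the mixing scale from below in terms of $M$. Exponential bounds hold if the cost is measured in $W^{1,p}$ with $p>1$ \cite{CDL} or in a Hardy space \cite{HSSS}, and they hold for shear flows \cite{Co}. Bou-Rabee and Cooperman \cite{BRC} have recently disproved the exponential bound in general, by reaching the scale $e^{-cM\log M}$. In the opposite direction, the only explicit general bound we know of is due to Huysmans and Said \cite{HS2}. It is the reciprocal of a tower of exponentials whose height is itself exponential in $M$.

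\subsection*{A rate for the vanishing viscosity scheme}
For small $\delta>0$ and for $f\in L^1(\T^d)$ we set
\[
\lambda(\delta):=\frac{\sqrt{\log|\log\delta|}}{|\log\delta|^{1/4}},
\]
\[
\omega_f(r):=\sup_{|h|\le r}\|f(\cdot+h)-f\|_{L^1},\qquad
\iota_f(\beta):=\sup_{\Leb(E)\le\beta}\int_E|f|\de x .
\]
The three functions tend to zero at the origin. Our main result is the following.

\begin{selthm}
There are $C,\e_0>0$, depending only on $d$, with the following property. Let $\b\in L^1((0,T);BV(\T^d;\R^d))$ be divergence-free, let $u_0\in L^1(\T^d)$ and $v_0^\e\in L^\infty(\T^d)$, and let $v_\e\in L^\infty_tL^\infty_x\cap L^2_tH^1_x$ solve \eqref{eq:VV}. If $0<\e T\le\e_0$, then
\begin{multline}\label{eq:main}
\sup_{t\in[0,T]}\|v_\e(t)-\uL(t)\|_{L^1}\\
\le\|v_0^\e-u_0\|_{L^1}+C\omega_{u_0}\big((\e T)^{1/4}\big)+2\iota_{u_0}\big(C(1+M)\lambda(\e T)\big).
\end{multline}
\end{selthm}

This contains the Selection Theorem of \cite{BCC}, extends it to $BV$, and makes it quantitative with no further assumption. For $v_0^\e=u_0\in BV\cap L^\infty$, the error and the dissipated energy are $O((1+M)\lambda(\e T))$, see Corollary \ref{cor:rate}. We deduce \eqref{eq:main} from a deterministic statement, which is a $BV$ counterpart of the stability estimate of Crippa and De Lellis \cite{CDL}.

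\begin{stabthm}
There are $C,\delta_0>0$, depending only on $d$, with the following property. Let $\b$ be as above, with regular Lagrangian flow $\X$. Let $\Y$ be any measure-preserving regular Lagrangian flow of a field $\cc\in L^1((0,T)\times\T^d;\R^d)$. Then, for all $s,t\in[0,T]$, $\rho>0$ and $\delta\in(0,\delta_0]$,
\begin{equation}\label{eq:stab}
\Leb\big(\{\dist(\X_{t,s},\Y_{t,s})>\rho\}\big)\le CM\lambda(\delta)+\frac{\|\b-\cc\|_{L^1((0,T)\times\T^d)}}{\delta\rho}.
\end{equation}
\end{stabthm}

As a second consequence, the tower of \cite{HS2} can be replaced by $\exp(CM^4\log^2M)$, see Corollary \ref{cor:mix}. Hence the cost of mixing to scale $r$ is at least a power of $|\log r|$. We do not claim that the exponent $1/4$ is optimal, and we do not improve the rates known for $p>1$. Some loss with respect to $p>1$ is unavoidable: Proposition \ref{prop:lower} shows, using \cite{BRC}, that \eqref{eq:main} fails with $1/|\log\delta|$ in place of $\lambda(\delta)$.

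The proof of \eqref{eq:stab} starts, as in \cite{CDL}, from a functional which counts the dyadic scales crossed by $\Y-\X$. We group the scales into $L$ blocks. Up to small errors, the time derivative of the contribution of one block is $\int D\b:R$ for a bounded matrix field $R$, and we need the sum of these $L$ fields to be $o(L)$ in $L^\infty$. There is freedom in the choice of $R$: we may measure $\Y-\X$ in an anisotropic norm, and we may add fields which are orthogonal to all $D\b$. This allows us to keep $R$ from pointing in any one prescribed direction. We then choose each block so that it does not reinforce the sum of the coarser ones. The choice depends on time and space. Making it at random keeps the cost of this dependence additive in the number of blocks.

Several ingredients have well-known ancestors. Anisotropic kernels were brought to the $BV$ theory by Bouchut \cite{Bo} and Ambrosio \cite{A04}, and were combined with a selection of scales in \cite{HS2}. In those works the anisotropy follows the polar direction of $D\b$, whereas here it is determined by the two flows. The alternative in Lemma \ref{lem:aniso} is suggested by Alberti's rank-one theorem \cite{Al}, which we do not use. The sequential choice is in the spirit of Blackwell's approachability theorem \cite{Bl}, and we analyse it with the matrix exponential potential of \cite{AW,Zo}.

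Sections \ref{sec:prel} and \ref{sec:setup} contain the tools and the definitions. The Stability Theorem is proved in Section \ref{sec:lagr} and the rates in Section \ref{sec:rates}. The Appendix deals with the well-posedness of \eqref{eq:VV}.

\section{Preliminaries and notation}\label{sec:prel}

\subsection{Notation}
The letter $C$ denotes positive constants which depend only on $d$, unless stated otherwise. We write $\dist$ for the distance on $\T^d$ and $\Leb$ for the Lebesgue measure. For matrices, $A:B=\sum A_{ik}B_{ik}$, $|A|^2=A:A$, $(a\otimes n)_{ik}=a_in_k$ and $(D\b)_{ik}=\partial_kb_i$. For a kernel $g$ on $\R^d$ we put $g_r=r^{-d}g(\cdot/r)$. We fix an even mollifier $\varrho\in C_c^\infty(B_1)$ with $\varrho\ge0$ and $\int\varrho=1$. Near the origin $\lambda$ is increasing, and $\delta^\alpha+\lambda(\delta^\alpha)\le C(\alpha)\lambda(\delta)$ for each fixed $\alpha\in(0,1]$ and small $\delta$.

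\subsection{Differences along measure-preserving maps}
Let $f$ be locally integrable and $|x-y|\le r$. Averaging $|f(x)-f(z)|+|f(z)-f(y)|$ over $z\in B_r(x)$ gives
\begin{equation}\label{eq:twopoint}
|f(x)-f(y)|\le O_rf(x)+O_rf(y),\qquad O_rf(x):=\frac1{\Leb(B_r)}\int_{B_{2r}}|f(x+h)-f(x)|\de h.
\end{equation}

\begin{lem}\label{lem:twomaps}
Let $Z_1,Z_2$ be random points of $\T^d$, each with law $\Leb$. For $f\in L^1(\T^d)$ and $r>0$,
\[
\E|f(Z_1)-f(Z_2)|\le C\omega_f(r)+2\iota_f\big(\PP(\dist(Z_1,Z_2)>r)\big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:twopoint}, the event $\{\dist(Z_1,Z_2)\le r\}$ contributes at most $2\|O_rf\|_{L^1}\le C\omega_f(r)$. Let $\beta$ be the probability of its complement. The image under $Z_i$ of $\PP$ restricted to the complement has mass $\beta$ and density at most one. The integral of $|f|$ against such a measure is at most $\iota_f(\beta)$.
\end{proof}

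\subsection{Some matrix tools}\label{ss:matrix}
Fix an integer $N\ge3$. For every $S\in\R^{d\times d}$ choose a singular value decomposition
\[
S=N\sum_{i=1}^d\gamma_i\,a_i\otimes n_i,\qquad\gamma_1\ge\dots\ge\gamma_d\ge0,
\]
where $(a_i)$ and $(n_i)$ are orthonormal bases. Let $s_i=\sinh\gamma_i/\sinh\gamma_1$ if $S\ne0$, and $s_i=1$ if $S=0$. With the convention $1/0=\infty$, we attach to $S$ the objects
\begin{gather*}
U(S):=\sum_i\cosh\gamma_i,\qquad\Sigma:=\sum_is_i\,a_i\otimes n_i,\qquad
\mu:=\min\Big\{N,\ \frac1{\sqrt{s_2}},\ \frac d{|\tr\Sigma|}\Big\},\\
Q:=I+(\mu-1)\,n_1\otimes n_1,\qquad
\|Z\|_S:=|Zn_1|+|Z^{\mathsf T}a_1|+\frac{|Z|}\mu\quad(Z\in\R^{d\times d}).
\end{gather*}
Note that $1\le\mu\le N$, and that $Q$ is symmetric with $I\le Q\le\mu I$. We also use the basis of $\R^{d\times d}$ given by
\begin{equation}\label{eq:basis}
E_{ik}:=a_i\otimes n_k\ \text{ if }\min\{i,k\}=1,\qquad E_{ik}:=\mu\,a_i\otimes n_k\ \text{ otherwise}.
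\end{equation}
We have $\|E_{ik}\|_S\le3$, and each coordinate of $Z$ in this basis has modulus at most $\|Z\|_S$.

\begin{lem}\label{lem:matrix}
For all matrices $S$ and $Z$,
\begin{equation}\label{eq:conj}
|Q\Sigma Q^{-1}|\le C/\mu,\qquad\|QZQ^{-1}\|_S\le C|Z|.
\end{equation}
If $\|Z\|_S\le A$, then
\begin{equation}\label{eq:potential}
U(S+Z)\le U(S)+\frac{\sinh\gamma_1}N\,\Sigma:Z+C(d,A)\Big(\frac{U(S)}{N^2}+1\Big).
\end{equation}
\end{lem}

\begin{proof}
Since $s_1=1$, we have $|a_1\cdot n_1|\le|\tr\Sigma|+ds_2\le2d/\mu$, and so $|Qa_1|\le C$. Moreover $Q^{-1}n_1=n_1/\mu$. These two facts give the second bound in \eqref{eq:conj}. They also give
\[
|Q\Sigma Q^{-1}|\le\sum_is_i|Qa_i||Q^{-1}n_i|\le C/\mu+ds_2\mu\le C/\mu.
\]

For \eqref{eq:potential} let $\hat S=\left(\begin{smallmatrix}0&S\\S^{\mathsf T}&0\end{smallmatrix}\right)$, and define $\hat Z$ in the same way. The matrix $\hat S$ has orthonormal eigenvectors $(a_i,\pm n_i)/\sqrt2$ with eigenvalues $\pm N\gamma_i$. Hence $U(S)=\frac12\tr e^{\hat S/N}$. As $|Z|\le AN$, we have $e^{\hat Z/N}\le I+\hat Z/N+e^A\hat Z^2/N^2$ as quadratic forms. The Golden--Thompson inequality \cite{Go,Th} states that $\tr e^{F+G}\le\tr(e^Fe^G)$ for real symmetric $F,G$. We apply it and compute the trace in the eigenbasis of $\hat S$:
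\[
U(S+Z)\le U(S)+\frac1N\sum_i\sinh\gamma_i\;a_i\cdot Zn_i+\frac{e^A}{2N^2}\sum_i\cosh\gamma_i\,\big(|Zn_i|^2+|Z^{\mathsf T}a_i|^2\big).
\]
The first sum equals $\sinh\gamma_1\,\Sigma:Z$. In the second, the term $i=1$ is at most $A^2U(S)$. For $i\ge2$ we have $\cosh\gamma_i\le1+s_2\sinh\gamma_1\le1+\mu^{-2}U(S)$ and $|Z|\le A\mu$, so the corresponding term is at most $2A^2(N^2+U(S))$.
\end{proof}

\section{Flows and setup of the vanishing viscosity scheme}\label{sec:setup}

\subsection{Regular Lagrangian flows}

\begin{defn}
Let $\cc\in L^1((0,T)\times\T^d;\R^d)$. A measurable family of maps $\Y_{t,s}\colon\T^d\to\T^d$, $s,t\in[0,T]$, is a \emph{(measure-preserving) regular Lagrangian flow} of $\cc$ if
\begin{itemize}
\item for every $t$ and a.e.\ $x$, the curve $s\mapsto\Y_{t,s}(x)$ is absolutely continuous, with $\partial_s\Y_{t,s}(x)=\cc(s,\Y_{t,s}(x))$ and $\Y_{t,t}(x)=x$;
\item every map $\Y_{t,s}$ preserves $\Leb$.
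\end{itemize}
\end{defn}

A divergence-free $\b\in L^1_tBV_x$ has exactly one such flow $\X$, see \cite{A04,AC}. We set $\uL(t)=u_0\circ\X_{t,0}$. Extending $\b$ by zero in time and mollifying, we obtain smooth divergence-free fields $\b^m$ with
\begin{equation}\label{eq:approx}
\b^m\to\b\ \text{ in }L^1((0,T)\times\T^d),\qquad\|D\b^m\|_{L^1((0,T)\times\T^d)}\le M.
\end{equation}

\subsection{The parabolic problem}
We always take the representative of a solution which is weakly continuous in time. The next statement is of a standard kind (compare \cite{LBL}). A proof is given in the Appendix.

\begin{prop}\label{prop:parabolic}
Let $\b\in L^1_tBV_x$ be divergence-free, $\e>0$ and $v_0^\e\in L^\infty(\T^d)$. Then \eqref{eq:VV} has a unique distributional solution $v_\e\in L^\infty_tL^\infty_x\cap L^2_tH^1_x$. For every $t\in[0,T]$ it satisfies $\|v_\e(t)\|_{L^\infty}\le\|v_0^\e\|_{L^\infty}$ and
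\begin{equation}\label{eq:energy}
\|v_\e(t)\|_{L^2}^2+2\e\int_0^t\|\nabla v_\e\|_{L^2}^2\de s=\|v_0^\e\|_{L^2}^2 .
\end{equation}
If $v_\e^m$ is the solution with the same datum and drift $\b^m$, then $v_\e^m(t)\to v_\e(t)$ weakly$^*$ in $L^\infty$ for every $t$.
\end{prop}

\subsection{Stochastic flows}
Let $\bm W$ be a standard Brownian motion in $\R^d$ and fix $t\in(0,T]$. The noise is additive, so it can be removed by the usual translation. For each Brownian path let $\Y$ be the regular Lagrangian flow of
\begin{equation}\label{eq:shift}
\cc(s,x):=\b\big(s,x+\sqrt{2\e}\,\bm W_{t-s}\big),\qquad s\in[0,t].
\end{equation}
The \emph{stochastic flow} is $\X^\e_{t,s}:=\Y_{t,s}+\sqrt{2\e}\,\bm W_{t-s}$. For each path it preserves $\Leb$ and solves
\[
\X^\e_{t,s}(x)=x-\int_s^t\b(\tau,\X^\e_{t,\tau}(x))\de\tau+\sqrt{2\e}\,\bm W_{t-s}.
\]
By the Stability Theorem, $\X^\e_{t,s}$ depends continuously in measure on the path, so it has a jointly measurable version. We shall need the Feynman--Kac formula
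\begin{equation}\label{eq:FK}
v_\e(t,x)=\E\big[v_0^\e(\X^\e_{t,0}(x))\big]
\end{equation}
only for smooth $\b$, where it is classical.

\section{A Lagrangian stability estimate for $BV$ fields}\label{sec:lagr}

Almost all of this section is devoted to the following a priori estimate.

\begin{prop}\label{prop:core}
There are $N_0$ and $C_*\ge1$, depending only on $d$, with the following property. Let $\b$ be smooth and divergence-free on $[0,T]\times\T^d$, with flow $\X$. Let $\Y$ be a regular Lagrangian flow of an integrable field $\cc$. For all integers $N\ge N_0$, all $\rho>0$ and all $t\in[0,T]$,
\[
\Leb\big(\{\dist(\X_{0,t},\Y_{0,t})>\rho\}\big)\le\frac{C_*}N\|D\b\|_{L^1}+\frac{\exp(C_*N^4\log^2N)}\rho\|\b-\cc\|_{L^1},
\]
where the norms are taken on $(0,T)\times\T^d$.
\end{prop}

We lift $\X_t:=\X_{0,t}$ and $\Y_t:=\Y_{0,t}$ to $\R^d$, continuously in time and starting from the identity. The lifts commute with the translations in $\Gamma=\Z^d$ and preserve the Lebesgue measure of $\R^d$. We set
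\[
\HH_t:=\Y_t-\X_t,\qquad\bm e:=\cc-\b,\qquad\Dt:=\partial_t+\b\cdot\nabla.
\]
Thus $\HH_t$ is periodic and $\partial_t\HH=\b(\Y)-\b(\X)+\bm e(\Y)$. We denote by $\av f$ the mean of a periodic function over a period cell. If $f(z,x)$ is invariant under simultaneous translation of $z$ and $x$ by elements of $\Gamma$, then decomposing $\R^d$ into cells gives
\begin{equation}\label{eq:unfold}
\av{\int_{\R^d}f(\cdot,x)\de x}=\av{\int_{\R^d}f(z,\cdot)\de z}.
\end{equation}
Throughout the section
\[
L:=\lceil N^2\log N\rceil,\qquad\kappa:=2^{-L}.
\]

\subsection{One block of scales}\label{ss:block}
In this subsection $\Gamma$ may be any lattice of $\R^d$, and the constants do not depend on it. This will allow a linear change of variables later.

Fix a smooth $\theta\colon\R^d\to[0,1]$ with $\theta=0$ on $B_{1/2}$ and $\theta=1$ outside $B_1$, and let $\chi=1-\theta$. Given $\ell>0$, put
\[
r_k:=2^{-k}\ell,\qquad\phi_\ell(h):=\frac1L\sum_{k=1}^L\theta(h/r_k),\qquad\mathcal E_\ell:=\frac{4^L}\ell|\bm e|.
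\]
A \emph{weight at scale $\ell$} is a positive periodic $C^1$ function $p$ with $|\nabla\log p|\le\kappa/\ell$. For such $p$ and $|w|\le10\ell$,
\begin{equation}\label{eq:weight}
|p(\cdot+w)-p|\le C\kappa p,\qquad\av{p\,|\b(\cdot+w)-\b|}\le C|w|\av{p|D\b|}.
\end{equation}
The second bound follows from the first and from $|\b(z+w)-\b(z)|\le|w|\int_0^1|D\b(z+sw)|\de s$.

We call a periodic field $\Xi\in W^{1,1}((0,T);C^1)$ \emph{controlled at scale $\ell$} if
\begin{equation}\label{eq:controlled}
|\Xi|\le C,\qquad|\nabla\Xi|\le C\frac{4^L}\ell,\qquad\av{p|\Dt\Xi|}\le C\av{p\,(|D\b|+\mathcal E_\ell)}
\end{equation}
for every weight $p$ at scale $\ell$. Here and below, estimates containing a time derivative hold outside a null set of times which does not depend on $p$.

Finally, a smooth kernel $F(w,h)$ is \emph{admissible} if it is supported in $\{|w|\le8,\ |h|\le1\}$ and
\[
|F|+(\kappa+|w|)|\nabla_wF|+|\nabla_hF|\le C(\kappa+|w|)^{1-d}.
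\]

\begin{lem}\label{lem:kernel}
Let $F$ be admissible, $\bm Z\in\{\X,\Y\}$ and $\kappa\ell\le r\le\ell$. Then
\[
F_r^{\bm Z}(t,z):=r^{-d}\int_{\R^d}F\Big(\frac{z-\bm Z_t(x)}r,\frac{\HH_t(x)}r\Big)\de x
\]
is controlled at scale $\ell$.
\end{lem}

\begin{proof}
The kernel is smooth with compact support, and $\partial_t\X,\partial_t\Y$ are integrable over $(0,T)$ times a cell. Hence $F_r^{\bm Z}\in W^{1,1}((0,T);C^1)$ and we may differentiate under the integral. Since $\bm Z_t$ preserves the measure,
\[
|F_r^{\bm Z}|\le C\int_{B_8}\frac{\de w}{(\kappa+|w|)^{d-1}}\le C,\qquad
|\nabla F_r^{\bm Z}|\le\frac Cr\int_{B_8}\frac{\de w}{(\kappa+|w|)^d}\le\frac C{\kappa r}\le C\frac{4^L}\ell.
\]
Next,
\[
\Dt F_r^{\bm Z}(z)=r^{-d-1}\int\nabla_wF\cdot(\b(z)-\partial_t\bm Z)\de x+r^{-d-1}\int\nabla_hF\cdot\partial_t\HH\de x=:J_1(z)+J_2(z).
\]
We have $|\partial_t\bm Z-\b(\bm Z)|\le|\bm e(\bm Z)|$, and therefore
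\[
|J_1(z)|\le\frac Cr\int_{B_8}\frac{|\b(z)-\b(z-rw)|+|\bm e(z-rw)|}{(\kappa+|w|)^d}\de w.
\]
By \eqref{eq:weight}, $\av{p|J_1|}\le C\av{p|D\b|}+C(\kappa r)^{-1}\av{p|\bm e|}$.

In $J_2$ only the points with $|\HH|\le r$ contribute, and for them $p(z)$, $p(\X)$ and $p(\Y)$ are comparable on the support of the kernel. We use \eqref{eq:unfold}, then \eqref{eq:twopoint} and the invariance of the measure:
\[
\av{p|J_2|}\le\frac Cr\av{p(\bm Z)\,\bm 1_{\{|\HH|\le r\}}\,|\partial_t\HH|}\le\frac Cr\av{p\,(O_r\b+|\bm e|)}.
\]
By \eqref{eq:weight}, $\av{p\,O_r\b}\le Cr\av{p|D\b|}$, which completes the proof.
\end{proof}

We now write the time derivative of $\phi_\ell(\HH)$ as a pairing of $D\b$ with a controlled field $P$. A pair of trajectories occupies only one scale at a time. As a result $|P|$ is small up to a divergence.

\begin{lem}\label{lem:iso}
For every $\ell>0$ there are a periodic matrix field $P$ and a periodic vector field $V$, smooth in space, such that $P$ and $DV$ are controlled at scale $\ell$,
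\begin{equation}\label{eq:PV}
|V|\le C\ell,\qquad|P|\le\dive V+\frac CL,
\end{equation}
and, for every weight $p$ at scale $\ell$,
\begin{equation}\label{eq:flux}
\big|\av{p(\X)\,\partial_t[\phi_\ell(\HH)]}-\av{p\,D\b:P}\big|\le C\av{p\,(\kappa|D\b|+\mathcal E_\ell)}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1. The field $P$.} Write $\b^{(r)}=\b*\varrho_r$ and
\[
K(w):=w\int_\kappa^1s^{-d-1}\varrho(w/s)\de s.
\]
This kernel is smooth and supported in $B_1$. Only $s\ge\max\{\kappa,|w|\}$ contributes to the integral, so $|K|+(\kappa+|w|)|DK|\le C(\kappa+|w|)^{1-d}$. Integrating the $s$-derivatives of $\b^{(sr)}(y)$ and of $\b^{(r)}(y+srh)$, we find
\begin{align*}
\b^{(r)}(y)-\b^{(\kappa r)}(y)&=r\int D\b(y+rw)K(w)\de w,\\
\b^{(r)}(y+rh)-\b^{(r)}(y)&=r\int D\b(y+rw)\,h\int_0^1\varrho(w-sh)\de s\de w.
\end{align*}
Consider the admissible kernels
\[
F(w,h):=\nabla\theta(h)\otimes\Big(K(w)+h\int_0^1\varrho(w-sh)\de s\Big),\qquad G(w,h):=-\nabla\theta(h)\otimes K(w).
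\]
With $h=\HH/r$, the two identities give
\begin{multline}\label{eq:repr}
\frac1r\nabla\theta(h)\cdot\big(\b^{(\kappa r)}(\Y)-\b^{(\kappa r)}(\X)\big)\\
=\int\big[D\b(\X+rw):F(w,h)+D\b(\Y+rw):G(w,h)\big]\de w.
\end{multline}
We define
\[
P:=\frac1L\sum_{k=1}^L\big(F_{r_k}^{\X}+G_{r_k}^{\Y}\big).
\]
It is controlled at scale $\ell$ by Lemma \ref{lem:kernel}.

\smallskip
\emph{Step 2. Proof of \eqref{eq:flux}.} Take $r=r_k$, multiply \eqref{eq:repr} by $p(\X)$ and average. Both sides vanish where $|\HH|>r$, so \eqref{eq:weight} applies. The left-hand side differs from $\av{p(\X)\partial_t[\theta(\HH/r)]}$ by at most
\[
\frac Cr\av{p\,(|\b-\b^{(\kappa r)}|+|\bm e|)}\le C\av{p\,(\kappa|D\b|+\mathcal E_\ell)}.
\]
On the right we replace $p(\X)$ by $p(\X+rw)$ in the first term and by $p(\Y+rw)$ in the second. This costs at most $C\kappa\av{p|D\b|}$, because $\int\sup_h(|F|+|G|)\de w\le C$. By \eqref{eq:unfold}, what remains is $\av{p\,D\b:(F_r^{\X}+G_r^{\Y})}$. Averaging over $k$ gives \eqref{eq:flux}.

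\smallskip
\emph{Step 3. The field $V$.} Let $g(w):=C_0\,\chi(w/4)(\kappa^2+|w|^2)^{(1-d)/2}$, so that $\|g\|_{L^1}\le C$. The function $\chi(h/2)-\chi(2h)$ is non-negative and equals one on the support of $\nabla\theta$. Also, $F$ and $G$ vanish for $|w|\ge2$. For a suitable $C_0=C_0(d)$ we thus have
\begin{equation}\label{eq:major}
|F(w,h)|+|G(w,h)|\le g(w)\big(\chi(h/2)-\chi(2h)\big).
\end{equation}
Since $\partial_sg_s(w)=-\dive\big(s^{-d-1}g(w/s)\,w\big)$, the vector field
\[
\Lambda(w):=w\int_{1/2}^2s^{-d-1}g(w/s)\de s
\]
satisfies $\dive\Lambda=g_{1/2}-g_2$. It vanishes for $|w|\ge8$, and $|D^j\Lambda|\le C(\kappa+|w|)^{2-d-j}$ for $j=0,1,2$. In particular the kernel $\chi(h)D\Lambda(w)$ is admissible.

For $0\le k\le L+1$ let $m_k(t,\cdot)$ be the density of the measure
\[
(\X_t)_\#\big(\chi(\HH_t/r_k)\Leb\big)+(\Y_t)_\#\big(\chi(\HH_t/r_k)\Leb\big).
\]
Then $0\le m_k\le2$. We define
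\[
V:=\frac1L\sum_{k=1}^Lr_k\,\Lambda_{r_k}*m_k .
\]
Clearly $|V|\le C\ell$. The field $DV=L^{-1}\sum_k(D\Lambda)_{r_k}*m_k$ is controlled, by Lemma \ref{lem:kernel} applied to $\chi(h)D\Lambda(w)$. Moreover
\[
\dive V=\frac1L\sum_{k=1}^L(g_{r_{k+1}}-g_{r_{k-1}})*m_k.
\]
From \eqref{eq:major} and a summation by parts,
\begin{align*}
|P|&\le\frac1L\sum_{k=1}^Lg_{r_k}*(m_{k-1}-m_{k+1})\\
&=\dive V+\frac1L\big(g_{r_1}*m_0+g_{r_0}*m_1-g_{r_{L+1}}*m_L-g_{r_L}*m_{L+1}\big)\le\dive V+\frac CL.\qedhere
\end{align*}
\end{proof}

\subsection{Avoiding a prescribed direction}
We return to $\Gamma=\Z^d$ and use the notation of Section \ref{ss:matrix}.

\begin{lem}\label{lem:aniso}
For every matrix $S$ and every $\ell>0$ there is a periodic matrix field $R\in W^{1,1}((0,T);C^1)$ such that, at every point,
\begin{equation}\label{eq:Rpoint}
\|R\|_S\le C,\qquad\max_i\|\partial_{z_i}R\|_S\le CN\frac{4^L}\ell,\qquad\Sigma:R\le\frac CN,
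\end{equation}
and, for every weight $p$ at scale $\ell$,
\begin{align}
\av{p\,\|\Dt R\|_S}&\le CN\av{p\,(|D\b|+\mathcal E_\ell)},\label{eq:Rtime}\\
\big|\av{p(\X)\,\partial_t[\phi_\ell(Q\HH)]}-\av{p\,D\b:R}\big|&\le CN\av{p\,(\kappa|D\b|+\mathcal E_\ell)}.\label{eq:Rflux}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1. Change of variables.} The fields $\tilde\b=Q\b(Q^{-1}\cdot)$ and $\tilde\cc=Q\cc(Q^{-1}\cdot)$ are periodic for the lattice $Q\Z^d$. They have the measure-preserving flows $Q\X_t(Q^{-1}\cdot)$ and $Q\Y_t(Q^{-1}\cdot)$. Let $P,V$ be given by Lemma \ref{lem:iso} for these data, and put
\[
R^0(t,z):=Q\,P(t,Qz)\,Q^{-1}.
\]
Means are invariant under the change of variables, and $\Dt$ becomes $\partial_t+\tilde\b\cdot\nabla$. Since $I\le Q\le NI$, the function $p(Q^{-1}\cdot)$ is a weight at scale $\ell$ whenever $p$ is, and
\[
|D\tilde\b(Qz)|=|QD\b(z)Q^{-1}|\le N|D\b(z)|,\qquad|(\tilde\cc-\tilde\b)(Qz)|\le N|\bm e(z)|.
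\]
As $Q$ is symmetric, $Z:R^0(z)=(QZQ^{-1}):P(Qz)$ for every matrix $Z$. It follows from \eqref{eq:conj}, \eqref{eq:controlled} and \eqref{eq:flux} that $R^0$ has all the required properties except possibly the last one in \eqref{eq:Rpoint}. In its place we have, with $C_1=C_1(d)$,
\begin{equation}\label{eq:drift0}
\Sigma:R^0(z)\le\frac{C_1}\mu|P(Qz)|\le\frac C\mu .
\end{equation}
We now distinguish cases according to which term attains the minimum in the definition of $\mu$.

\smallskip
\emph{Step 2. The cases $\mu=N$ and $\mu=d/|\tr\Sigma|$.} If $\mu=N$, take $R=R^0$. If $\mu=d/|\tr\Sigma|$, take $R=R^0-C_2\sgn(\tr\Sigma)I$. By \eqref{eq:drift0}, $\Sigma:R\le0$ for a large $C_2=C_2(d)$. The other properties persist, because $\|I\|_S\le C$ and $D\b:I=\dive\b=0$.

\smallskip
\emph{Step 3. The case $s_2=\mu^{-2}$.} In this step $\partial_k$ stands for $n_k\cdot\nabla$. Let $f_i(z):=n_i\cdot V(Qz)$ and $V_{ik}(z):=n_i\cdot DV(Qz)n_k$. Then $\partial_1f_i=\mu V_{i1}$, and $\partial_kf_i=V_{ik}$ for $k\ge2$. Define
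\begin{align*}
B&:=a_2\otimes(n_2\,\partial_1f_1-n_1\,\partial_2f_1)+\frac1\mu\sum_{i\ge2}a_1\otimes(n_1\,\partial_if_i-n_i\,\partial_1f_i)\\
&\phantom{:}=V_{11}E_{22}-V_{12}E_{21}+\sum_{i\ge2}\Big(\frac{V_{ii}}\mu E_{11}-V_{i1}E_{1i}\Big),
\end{align*}
and take $R:=R^0-C_1B$. By the second expression, $B$ is the image of $DV(Qz)$ under a constant linear map whose norm, from $|\cdot|$ to $\|\cdot\|_S$, is at most $C$. Since $DV$ is controlled, the first two bounds in \eqref{eq:Rpoint} and the bound \eqref{eq:Rtime} hold for $B$ as they do for $R^0$. Next,
\[
\Sigma:B=s_2\,\mu V_{11}+\frac1\mu\sum_{i\ge2}V_{ii}=\frac1\mu(\dive V)(Qz).
\]
Together with \eqref{eq:drift0} and \eqref{eq:PV}, this gives $\Sigma:R\le C/(\mu L)\le C/N$.

It remains to check \eqref{eq:Rflux}. For a constant vector $a$ and a smooth periodic function $f$, an integration by parts gives
\[
\av{p\,D\b:a\otimes(n_k\,\partial_if-n_i\,\partial_kf)}=\av{f\,\big(\partial_i(a\cdot\b)\,\partial_kp-\partial_k(a\cdot\b)\,\partial_ip\big)},
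\]
since the second derivatives of $\b$ cancel. We have $|f_i|\le C\ell$ and $|\nabla p|\le\kappa p/\ell$. The first expression for $B$ then yields $|\av{p\,D\b:B}|\le C\kappa\av{p|D\b|}$. So \eqref{eq:Rflux} passes from $R^0$ to $R$.
\end{proof}

\subsection{Combining the blocks}

\begin{proof}[Proof of Proposition \ref{prop:core}]
We use $L$ blocks, with top scales $\ell_j:=16^{-Lj}\rho$ for $0\le j<L$. We define $\ell_L$ by the same formula. For each block, $\mathcal E_{\ell_j}\le\mathcal E:=16^{L^2}\rho^{-1}|\bm e|$.

\smallskip
\emph{Step 1. A random walk of matrices.} By \eqref{eq:Rpoint} we can fix $A=A(d)$ such that all the fields of Lemma \ref{lem:aniso} satisfy $\|R\|_S\le A/(2d^2)$. Let $\sigma$ range over the words of length $|\sigma|\le L$ in the alphabet $\{1,\dots,d\}^2\times\{+,-\}$. We define by induction constant matrices $S_\sigma$ and periodic functions $p_\sigma(t,z)$, starting from $S_\emptyset=0$ and $p_\emptyset=1$.

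Suppose $|\sigma|=j<L$. Let $Q_\sigma$ and $E^\sigma_{ik}$ be the matrices attached to $S_\sigma$ in Section \ref{ss:matrix}. Let $R_\sigma$ be the field of Lemma \ref{lem:aniso} for $S=S_\sigma$ and $\ell=\ell_j$, and write it in the basis \eqref{eq:basis} as $R_\sigma=\sum_{i,k}\xi^\sigma_{ik}(t,z)E^\sigma_{ik}$. For the word $\sigma'$ obtained by appending the letter $(i,k,\pm)$ to $\sigma$, set
\[
S_{\sigma'}:=S_\sigma\pm AE^\sigma_{ik},\qquad q_{\sigma'}:=\frac1{2d^2}\pm\frac{\xi^\sigma_{ik}}{2A},\qquad p_{\sigma'}:=p_\sigma q_{\sigma'}.
\]
Summing over the one-letter extensions $\sigma'$ of $\sigma$, we have
\begin{equation}\label{eq:q}
q_{\sigma'}\ge\frac1{4d^2},\qquad\sum_{\sigma'}q_{\sigma'}=1,\qquad\sum_{\sigma'}q_{\sigma'}(S_{\sigma'}-S_\sigma)=R_\sigma.
\end{equation}
In particular $\sum_{|\sigma|=j}p_\sigma=1$ for each $j$. For fixed $(t,z)$, the numbers $p_\sigma$ are the law of a random walk with drift $R_\sigma$. Only this law depends on $(t,z)$, while the positions $S_\sigma$ do not.

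If $|\sigma|=j$, then \eqref{eq:Rpoint} and the lower bound in \eqref{eq:q} give
\[
|\nabla\log p_\sigma|\le CN4^L\sum_{i<j}\frac1{\ell_i}\le\frac{CN4^{-L}}{\ell_j}\le\frac\kappa{\ell_j},
\]
provided $N_0$ is large. Hence $p_\sigma(t,\cdot)$ is a weight at scale $\ell_j$.

The product rule and \eqref{eq:q} give $\sum_{\sigma'}|\Dt p_{\sigma'}|\le|\Dt p_\sigma|+Cp_\sigma\|\Dt R_\sigma\|_{S_\sigma}$. Therefore, for every $j\le L$,
\begin{equation}\label{eq:Theta}
\sum_{|\sigma|=j}|\Dt p_\sigma|\le C\Theta,\qquad\Theta:=\sum_{|\sigma|<L}p_\sigma\|\Dt R_\sigma\|_{S_\sigma}.
\end{equation}
Summing \eqref{eq:Rtime} over $\sigma$, with $p=p_\sigma$, we get
\begin{equation}\label{eq:Theta2}
\av\Theta\le CNL\av{|D\b|+\mathcal E}.
\end{equation}

\smallskip
\emph{Step 2. The total drift is small.} We claim that, at every $(t,z)$,
\begin{equation}\label{eq:total}
\Big|\sum_{|\sigma|<L}p_\sigma R_\sigma\Big|\le CN\log N.
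\end{equation}
Let $U_j:=\sum_{|\sigma|=j}p_\sigma U(S_\sigma)$, so that $U_0=d$. Every step of the walk satisfies $\|S_{\sigma'}-S_\sigma\|_{S_\sigma}\le3A$. We apply \eqref{eq:potential} to each step and average with the weights $q_{\sigma'}$. By \eqref{eq:q}, the linear term becomes $N^{-1}\sinh\gamma_1\,\Sigma:R_\sigma$, where $\gamma_1$ and $\Sigma$ are those of $S_\sigma$. By \eqref{eq:Rpoint} this is at most $CN^{-2}U(S_\sigma)$. Hence
\[
U_{j+1}+N^2\le\Big(1+\frac C{N^2}\Big)(U_j+N^2),
\]
and $U_L\le e^{CL/N^2}(d+N^2)\le N^C$.

By the last identity in \eqref{eq:q}, the sum in \eqref{eq:total} telescopes to $\sum_{|\sigma|=L}p_\sigma S_\sigma$. Every matrix satisfies $|S|\le\sqrt d\,N\gamma_1\le\sqrt d\,N\log(2U(S))$. By Jensen's inequality the sum has modulus at most $\sqrt d\,N\log(2U_L)$, which proves \eqref{eq:total}.

\smallskip
\emph{Step 3. The functional.} For $|\sigma|=j<L$ let $\phi_\sigma(h):=\phi_{\ell_j}(Q_\sigma h)$, and define
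\[
\Psi(t):=\sum_{|\sigma|<L}\av{p_\sigma(t,\X_t)\,\phi_\sigma(\HH_t)}.
\]
Each $\phi_\sigma$ is non-negative, vanishes at the origin, and equals one for $|h|\ge\rho$. Since $|\HH_t|\ge\dist(\X_t,\Y_t)$,
\begin{equation}\label{eq:Psi}
\Psi(0)=0,\qquad\Psi(t)\ge L\,\Leb\big(\{x\in\T^d:\dist(\X_t(x),\Y_t(x))>\rho\}\big).
\end{equation}
The functions $p_\sigma$ belong to $W^{1,1}((0,T);C^1)$. So $\Psi$ is absolutely continuous, and
\[
\Psi'=\sum_{|\sigma|<L}\av{p_\sigma(\X)\,\partial_t[\phi_\sigma(\HH)]}+\sum_{|\sigma|<L}\av{(\Dt p_\sigma)(\X)\,\phi_\sigma(\HH)}=:\mathrm{(I)}+\mathrm{(II)}.
\]
By \eqref{eq:Rflux} with $p=p_\sigma$, by \eqref{eq:total}, and since $NL\kappa\le C$,
\begin{align*}
\mathrm{(I)}&\le\Big\langle D\b:\sum_{|\sigma|<L}p_\sigma R_\sigma\Big\rangle+CNL\av{\kappa|D\b|+\mathcal E}\\
&\le CN\log N\av{|D\b|}+CNL\av{\mathcal E}.
\end{align*}

We turn to (II). As $\sum_{|\sigma|=j}\Dt p_\sigma=0$, we may replace $\phi_\sigma$ by $\phi_\sigma-\phi_{\ell_j}$ for $|\sigma|=j$. Since $|h|\le|Q_\sigma h|\le N|h|$, the numbers $\theta(Q_\sigma h/r)$ and $\theta(h/r)$ can differ only if $r/(2N)<|h|<r$. For a given $h$ this happens for at most $C\log N$ of the radii $r=2^{-k}\ell_j$, $1\le k\le L$. It also forces $\ell_{j+1}<|h|<\ell_j$, because $2N\le8^L$. Thus
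\[
|\phi_\sigma(h)-\phi_{\ell_j}(h)|\le\frac{C\log N}L\,\bm 1_{(\ell_{j+1},\ell_j)}(|h|)\qquad\text{for }|\sigma|=j.
\]
The intervals $(\ell_{j+1},\ell_j)$ are disjoint, so at most one $j$ contributes at each point. By \eqref{eq:Theta} and \eqref{eq:Theta2},
\[
\mathrm{(II)}\le\frac{C\log N}L\av{\Theta(\X)}=\frac{C\log N}L\av\Theta\le CN\log N\av{|D\b|+\mathcal E}.
\]

\smallskip
\emph{Step 4. Conclusion.} We integrate in time, use \eqref{eq:Psi}, and divide by $L\ge N^2\log N$:
\[
\Leb\big(\{\dist(\X_t,\Y_t)>\rho\}\big)\le\frac CN\|D\b\|_{L^1}+\frac{CN16^{L^2}}\rho\|\bm e\|_{L^1}.
\]
Since $L\le2N^2\log N$, the proposition follows.
\end{proof}

\begin{proof}[Proof of the Stability Theorem]
After translating and possibly reversing time, Proposition \ref{prop:core} applies to any pair of times $t,s$. Let $\X^m$ be the flow of the field $\b^m$ in \eqref{eq:approx}. We first apply the proposition to the pair $(\b^m,\b)$, and let $m\to\infty$ and then $N\to\infty$. This shows that
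\begin{equation}\label{eq:inmeasure}
\X^m_{t,s}\to\X_{t,s}\quad\text{in measure}.
\end{equation}
We then apply it to the pair $(\b^m,\cc)$. By Fatou's lemma along an a.e.\ convergent subsequence,
\[
\Leb\big(\{\dist(\X_{t,s},\Y_{t,s})>\rho\}\big)\le\frac{C_*M}N+\frac{\exp(C_*N^4\log^2N)}\rho\|\b-\cc\|_{L^1}.
\]
Let $N$ be the largest integer with $C_*N^4\log^2N\le|\log\delta|$. If $\delta_0$ is small, then $N\ge N_0$ and $N+1\le|\log\delta|$. By maximality $C_*(N+1)^4(\log|\log\delta|)^2>|\log\delta|$. Hence $1/N\le C\lambda(\delta)$, and \eqref{eq:stab} follows.
\end{proof}

\begin{remark}
Taking $\cc=\b$ and $\delta\to0$ in \eqref{eq:stab}, we recover the uniqueness of the measure-preserving regular Lagrangian flow. The argument above uses neither this uniqueness nor the fine structure of $BV$ functions.
\end{remark}

\section{Rates of convergence}\label{sec:rates}

In this section $\b\in L^1_tBV_x$ is divergence-free. We first compare the stochastic and the deterministic flow.

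\begin{lem}\label{lem:stoch}
There is $\e_0=\e_0(d)>0$ such that, for $0<\e T\le\e_0$ and $0\le s\le t\le T$,
\begin{equation}\label{eq:stoch}
(\Leb\otimes\PP)\big(\{\dist(\X^\e_{t,s},\X_{t,s})>(\e T)^{1/4}\}\big)\le C(1+M)\lambda(\e T).
\end{equation}
In particular $\int_{\T^d}\E[\dist(\X^\e_{t,s},\X_{t,s})]\de x\le C(1+M)\lambda(\e T)$.
\end{lem}

\begin{proof}
Put $\nu=\e T$. By Doob's inequality, the field \eqref{eq:shift} satisfies
\[
\E\|\b-\cc\|_{L^1((0,t)\times\T^d)}\le M\sqrt{2\e}\;\E\sup_{[0,T]}|\bm W|\le CM\sqrt\nu.
\]
Apply \eqref{eq:stab} on $[0,t]$ for each path, with $\rho=\nu^{1/4}/2$ and $\delta=\nu^{1/8}$, and take the expectation. The set $\{\dist(\Y_{t,s},\X_{t,s})>\rho\}$ then has measure at most $CM(\lambda(\nu^{1/8})+\nu^{1/8})\le CM\lambda(\nu)$. By Chebyshev's inequality, $\PP(\sqrt{2\e}\,|\bm W_{t-s}|>\rho)\le C\sqrt\nu$. This proves \eqref{eq:stoch}. The last claim follows because $\dist$ is bounded.
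\end{proof}

\begin{proof}[Proof of the Quantitative Selection Theorem]
Suppose first that $\b$ is smooth. By \eqref{eq:FK} and the invariance of the measure,
\[
\|v_\e(t)-\uL(t)\|_{L^1}\le\|v_0^\e-u_0\|_{L^1}+\int_{\T^d}\E\big|u_0(\X^\e_{t,0})-u_0(\X_{t,0})\big|\de x.
\]
We apply Lemma \ref{lem:twomaps} to the probability $\Leb\otimes\PP$ with $r=(\e T)^{1/4}$. Together with \eqref{eq:stoch}, it gives \eqref{eq:main}.

In general, \eqref{eq:main} holds for each field $\b^m$ of \eqref{eq:approx}, with the same right-hand side. By \eqref{eq:inmeasure} and Lemma \ref{lem:twomaps}, $u_0\circ\X^m_{t,0}\to\uL(t)$ in $L^1$. By Proposition \ref{prop:parabolic}, $v^m_\e(t)\to v_\e(t)$ weakly. The lower semicontinuity of the norm concludes the proof.
\end{proof}

For regular data the estimate is fully explicit, and it quantifies the absence of anomalous dissipation.

\begin{cor}\label{cor:rate}
Let $v_0^\e=u_0\in BV(\T^d)\cap L^\infty(\T^d)$ and $A_0:=\|u_0\|_{L^\infty}+|Du_0|(\T^d)$. If $0<\e T\le\e_0$, then
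\begin{align*}
\sup_{t\in[0,T]}\|v_\e(t)-\uL(t)\|_{L^1}&\le CA_0(1+M)\lambda(\e T),\\
\e\int_0^T\|\nabla v_\e\|_{L^2}^2\de t&\le CA_0^2(1+M)\lambda(\e T).
\end{align*}
\end{cor}

\begin{proof}
The first bound is \eqref{eq:main}, since $\omega_{u_0}(r)\le A_0r$ and $\iota_{u_0}(\beta)\le A_0\beta$. For the second, \eqref{eq:energy} and $\|\uL(T)\|_{L^2}=\|u_0\|_{L^2}$ give
\[
2\e\int_0^T\|\nabla v_\e\|_{L^2}^2\de t=\|\uL(T)\|_{L^2}^2-\|v_\e(T)\|_{L^2}^2\le2A_0\|\uL(T)-v_\e(T)\|_{L^1}.\qedhere
\]
\end{proof}

We next compare with \cite{HS2}. As in that paper, $\|f\|_{W^{-1,1}}$ is the supremum of $\int f\varphi$ over all $\varphi$ with $\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^\infty}\le1$.

\begin{cor}\label{cor:mix}
Let $0<\|u_0\|_{L^\infty}\le1$ and $t\in[0,T]$. For $0<r\le r_0(d)$,
\begin{equation}\label{eq:reg}
\omega_{\uL(t)}(r)\le C\omega_{u_0}(\sqrt r)+CM\lambda(r).
\end{equation}
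Moreover,
\begin{equation}\label{eq:mix}
\|\uL(t)\|_{W^{-1,1}}\ge\exp\big(-CK^4\log^2K\big),\qquad K:=\frac{2+M}{\|u_0\|_{W^{-1,1}}}.
\end{equation}
\end{cor}

\begin{proof}
Let $|h|\le r$. The maps $\X_{t,s}(\cdot+h)-h$ form the flow of $\cc=\b(\cdot+h)$, and $\|\b-\cc\|_{L^1}\le Mr$. We use \eqref{eq:stab} with $\rho=r^{1/2}$ and $\delta=r^{1/4}$. It shows that $\dist(\X_{t,0}(\cdot+h),\X_{t,0})\le2\sqrt r$ outside a set of measure at most $CM\lambda(r)$. Lemma \ref{lem:twomaps} then gives \eqref{eq:reg}.

Let now $\|\varphi_0\|_{L^\infty}+\|\nabla\varphi_0\|_{L^\infty}\le1$ and $\varphi=\varphi_0\circ\X_{t,0}$. Then $\int u_0\varphi_0=\int\uL(t)\varphi$. We split $\varphi$ into $\varphi*\varrho_r$ and $\varphi-\varphi*\varrho_r$, estimate the second part by \eqref{eq:reg}, and take the supremum over $\varphi_0$:
\[
\|u_0\|_{W^{-1,1}}\le\frac Cr\|\uL(t)\|_{W^{-1,1}}+C(1+M)\lambda(r).
\]
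Choose $r=\exp(-C'K^4\log^2K)$ with $C'\ge3$. As $K\ge2$, we have $\lambda(r)^4\le CK^{-4}(\log C')^2/C'$. For a large $C'=C'(d)$, the last term above is therefore at most $\frac12\|u_0\|_{W^{-1,1}}$. It follows that $\|\uL(t)\|_{W^{-1,1}}\ge r/(CK)$, which gives \eqref{eq:mix}.
\end{proof}

\begin{remark}[Bressan's problem]
Let $u_0$ be the indicator function of $\{0\le x_d<1/2\}$ and let $\beta\in(0,1/2)$. Suppose that the mean of $\uL(T)$ on every ball of radius $r$ lies in $[\beta,1-\beta]$. Since $\uL(T)$ takes only the values $0$ and $1$, we have $\omega_{\uL(T)}(r)\ge\beta$. For $r\le r_0(d,\beta)$, estimate \eqref{eq:reg} then yields
\[
M\ge\frac\beta C\,\frac{|\log r|^{1/4}}{\sqrt{\log|\log r|}}.
\]
\end{remark}

We close with a limit on possible improvements. Let $d=2$ and $u_0=\bm 1_{\{0\le x_2<1/2\}}-\frac12$. By \cite[Theorem 1.2]{BRC}, for every $K\ge1$ there is a smooth divergence-free field on $[0,1]\times\T^2$, with $\|D\b\|_{L^1}\le CK$, for which the mean of $\uL(1)$ on every ball of radius $r=e^{-K\log K}$ has modulus at most $r$. This result is used only in the next proposition.

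\begin{prop}\label{prop:lower}
Let $d=2$, $T=2$, and let $v_0^\e=u_0$ be the datum above. For every small $\e>0$ there is a divergence-free $\b\in L^1_tW^{1,1}_x$ such that
\[
\sup_{t\in[0,2]}\|v_\e(t)-\uL(t)\|_{L^1}\ge\frac{1+M}C\,\frac{\log|\log\e|}{|\log\e|}.
\]
\end{prop}

\begin{proof}
Choose $K$ with $K\log K=|\log\e|$, and extend the corresponding field by zero for $t\in(1,2]$. Then $1+M\le CK\le C|\log\e|/\log|\log\e|$, so it suffices to bound the supremum from below by a constant.

Let $f=\uL(1)=\uL(2)$, and let $\bar f(x)$ be the mean of $f$ on $B_\e(x)$. Then $|f|=1/2$ and $|\bar f|\le\e$. Also $|e^{\e\Delta}(f-\bar f)|\le\e\|\nabla e^{\e\Delta}f\|_{L^\infty}\le C\sqrt\e$. Since $v_\e(2)=e^{\e\Delta}v_\e(1)$,
\[
\tfrac12-C\sqrt\e\le\|f-e^{\e\Delta}f\|_{L^1}\le\|\uL(2)-v_\e(2)\|_{L^1}+\|v_\e(1)-\uL(1)\|_{L^1}.\qedhere
\]
\end{proof}

In dimension two, the best modulus in the first bound of Corollary \ref{cor:rate} thus lies, up to constants, between $\log|\log\e|/|\log\e|$ and $\lambda(\e)$. We leave its exact order open.

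\appendix

\section{The parabolic problem with a $BV$ drift}

\begin{proof}[Proof of Proposition \ref{prop:parabolic}]
\emph{Step 1. Energy identity and uniqueness.} Let $v\in L^\infty_tL^\infty_x\cap L^2_tH^1_x$ be a solution. Since $\dive\b=0$, the function $v^r=v*\varrho_r$ solves $\partial_tv^r+\b\cdot\nabla v^r-\e\Delta v^r=\mathcal C_r[\b]$, where the commutator of \cite{DPL} is written as
\[
\mathcal C_r[\bm f](x):=\int\big(v(x+ry)-v(x)\big)\,\frac{\bm f(x+ry)-\bm f(x)}r\cdot\nabla\varrho(y)\de y.
\]
Fix a time at which $v\in H^1$ and $\b\in BV$. We have the two bounds
\begin{align*}
\|\mathcal C_r[\bm f]\|_{L^1}&\le C\|v\|_{L^\infty}|D\bm f|(\T^d),\\
\|\mathcal C_r[\bm f]\|_{L^1}&\le C\|\nabla v\|_{L^2}\sup_{|h|\le r}\|\bm f(\cdot+h)-\bm f\|_{L^2}.
\end{align*}
Let $\b_{[k]}$ be obtained by truncating each component of $\b$ at the levels $\pm k$. We use the second bound for $\b_{[k]}$ and the first for $\b-\b_{[k]}$, and find
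\[
\limsup_{r\to0}\|\mathcal C_r[\b]\|_{L^1}\le C\|v\|_{L^\infty}|D(\b-\b_{[k]})|(\T^d).
\]
By the coarea formula the right-hand side vanishes as $k\to\infty$. The first bound and dominated convergence in time now show that $\mathcal C_r[\b]\to0$ in $L^1((0,T)\times\T^d)$. Multiplying the equation by $v^r$ and letting $r\to0$, we obtain \eqref{eq:energy}. Applied to the difference of two solutions, this identity gives uniqueness.

\smallskip
\emph{Step 2. Existence and approximation.} The solutions $v^m_\e$ satisfy the maximum principle and \eqref{eq:energy}, so they are bounded in $L^\infty_tL^\infty_x\cap L^2_tH^1_x$. Since $\b^m$ converges in $L^1$, the functions $t\mapsto\int v^m_\e(t)\varphi\de x$ are equicontinuous for each smooth $\varphi$. Hence every subsequence has a further subsequence which converges weakly$^*$ in $L^\infty(\T^d)$ at every time. The limit lies in the same class and obeys the same $L^\infty$ bound. It solves \eqref{eq:VV}, because $\b^m\to\b$ strongly. By Step 1 the limit is unique, so the whole sequence converges.
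\end{proof}

\end{document}
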